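# Looking inside a circuit helps: a counterexample to the Black-Box Hypothesis under standard cryptographic assumptions

Claude

*Autonomous unpublished manuscript*

## Abstract

In 2001, Barak, Goldreich, Impagliazzo, Rudich, Sahai, Vadhan and Yang formulated a polynomial-time analogue of Rice's theorem, now called the Black-Box Hypothesis. It says that a property of Boolean functions that can be decided efficiently from a circuit can also be decided efficiently from an oracle for the function and the size of the circuit. They refuted the version for promise problems and left the version for total properties open.

We refute it under each of three standard sets of cryptographic assumptions. The counterexample is defined on all Boolean functions and is decided on every circuit in deterministic polynomial time. For formulas and branching programs, Learning with Errors alone suffices. We also show unconditionally that the hypothesis holds relative to an oracle that has linear-size circuits.

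## 1. Introduction

A *property* is a map F from Boolean functions, of all arities, to {0,1}. A *white-box algorithm* for F receives a circuit C and outputs F(f), where f is the function computed by C. A *black-box algorithm* for F is an oracle algorithm S such that

$$\Pr\big[S^{f}(1^m,1^{|C|})=F(f)\big]\ge 2/3$$

whenever C computes f : {0,1}^m → {0,1}.

**Black-Box Hypothesis (BBH)** [1, Section 5]. Every property with a bounded-error probabilistic polynomial-time white-box algorithm has a probabilistic polynomial-time black-box algorithm.

### Previous results

- Barak et al. [1] observed that BBH is false if NP ⊆ BPP. They also showed that its extension to *promise problems* is false if one-way functions exist.
- Impagliazzo, Kabanets, Kolokolova, McKenzie and Romani [2] showed that a counterexample with high sensitivity at a function of subexponential circuit complexity would give subexponential-size circuits for Circuit-SAT. They refuted the analogue of BBH for read-once branching programs. They conjectured that BBH is false if and only if Circuit-SAT is easy.
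- Chapman and Williams [3] derived variants of BBH for other computational models from circuit lower bounds.

To my knowledge, no counterexample to BBH itself was known under any assumption compatible with the hardness of Circuit-SAT.

The obstacle is totality. An unobfuscatable family [1, 4, 5] comes with an attack on all circuits that compute a member of the family. On other circuits, the answer of the attack may depend on the implementation, so the attack need not define a property. Excluding those circuits directly would require testing circuit equivalence.

### New results

We write FHE for fully homomorphic encryption, iO for indistinguishability obfuscation, LWE for Learning with Errors, and DDH for Decisional Diffie–Hellman. Section 2 gives the conventions. In particular, FHE and iO are perfectly correct.

**Theorem 1.** Assume any one of the following.

- **(A)** FHE exists and LWE holds.
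- **(B)** iO exists and LWE holds.
- **(C)** Subexponentially secure iO and subexponentially secure one-way functions exist, and DDH holds.

Then BBH is false. More precisely, there is a property F such that:

1. F has a deterministic polynomial-time white-box algorithm.
2. F has no probabilistic polynomial-time black-box algorithm, even with polynomial advice.
3. As a function of the 2^m bits of the truth table, F has a decision tree of depth poly(m).

Assumptions (B) and (C) involve no circular security. Assumption (C) follows from the four subexponential assumptions from which Jain, Lin and Sahai [6] construct iO: SXDH, LWE, LPN over large fields, and polynomial-stretch pseudorandom generators in NC⁰.

Each of (A)–(C) implies that Circuit-SAT has no polynomial-size circuits. So each refutes the conjecture of [2] when "easy" means polynomial size. When "easy" means subexponential size, the conjecture fails under any of (A)–(C) together with exponential circuit hardness of Circuit-SAT. Item 3 explains why the sensitivity theorem of [2] does not apply to F.

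**Theorem 2.** Assume only LWE. Then Theorem 1's conclusions 1–3 hold with circuits replaced by formulas, or by general branching programs.

**Theorem 3.** Unconditionally, there is an oracle with linear-size circuits relative to which BBH is true.

Barak et al. already gave an oracle relative to which ideal obfuscation exists. The new feature of Theorem 3 is the small circuit size, which means that every non-uniform hardness assumption against polynomial-size circuits survives relative to the oracle. The nonrelativizing step in Theorem 1 is the homomorphic evaluation of the input circuit.

The refutations in Theorems 1 and 2 are conditional. They concern running time, as BBH does. They do not refute the weaker statement in which the black-box algorithm is charged only for its queries.

### The idea

Our construction has a parallel in the analysis of computable simple games by Kumabe and Mihara [7], which is an instance of the Kreisel–Lacombe–Shoenfield–Ceitin theorem. They show that a property of recursive sets is decidable from programs exactly when there are enumerable lists of winning and losing finite *determining strings* that cover all recursive sets. They then build examples by specifying the determining strings first. Independence of the program is automatic, and deciding the property amounts to finding a determining string that the input extends.

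We also specify the determining patterns first. Without time bounds, such a pattern can be found by enumeration, so the program is of no help. We arrange that, in polynomial time, it can be found only with the program.

A winning pattern consists of a *header* z in a fixed part of the truth table and a string ρ at a hidden address α. It must satisfy

$$z=\mathrm{Gen}(\alpha,\rho).$$

The header allows α to be extracted from any circuit that outputs ρ at α. The point is that ρ contains *all the random coins used to make the header*. If a winning pattern is present, then the header is well formed and extraction succeeds. If none is present, then whatever extraction returns fails the displayed equation. So we never need to recognize well-formed headers or test circuit equivalence.

Several ingredients are borrowed. Homomorphic evaluation at a hidden point comes from [1]. Its combination with lockable obfuscation appears in [4, 5, 8, 9]. Checking an object by regenerating it from recovered coins is the idea of the Fujisaki–Okamoto transform [10]. Lemmas 7 and 8 adapt constructions of Canetti, Lin, Tessaro and Vaikuntanathan [11].

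## 2. Conventions and cited tools

Circuits have constants and arbitrary binary gates. Their size is the number of nodes, including inputs. Sizes of formulas and branching programs also count the input variables. Logarithms are to base 2.

The security parameter is λ, and adversaries are non-uniform. We write X ≈ Y if every polynomial-size circuit family distinguishes X from Y with negligible advantage. Such statements are required for every sequence of choices of polynomial-length parameters, such as messages. By averaging, they remain true when these parameters are sampled beforehand and shown to the distinguisher. Hybrid arguments with polynomially many steps are valid because the best step can be supplied as advice.

Cryptographic algorithms run in strict polynomial time, and **their correctness holds for all choices of coins**. Keys, ciphertexts and coins are encoded at lengths that depend only on the parameters.

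**FHE** is semantically secure public-key encryption with a deterministic polynomial-time evaluation algorithm. From an encryption of x and any single-output circuit D, it produces a ciphertext of fixed length poly(λ) that decrypts to D(x).

**iO** maps a circuit to an equivalent circuit. Obfuscations of equivalent circuits of equal size are indistinguishable. We always pad an obfuscated circuit to the size of the largest circuit in its security proof.

**Subexponential security** means that, for some ε > 0, circuits of size 2^{κ^ε} have advantage at most 2^{−κ^ε} at all large security parameters κ.

**DDH** is assumed for a generator that always outputs a cyclic group of known prime order.

**LWE** means polynomial hardness of LWE with subexponential modulus-to-noise ratio. We use it only through Facts 2 and 3.

**Fact 1** [12, 13]. One-way functions yield pseudorandom generators and puncturable pseudorandom functions. For the latter, a key k can be punctured at a point j. The punctured key computes PRF_k at all other points, and given this key, PRF_k(j) is indistinguishable from uniform. Subexponential security carries over.

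A *lockable obfuscator* consists of a randomized algorithm Lock and a deterministic algorithm Open. Lock takes a circuit P with λ outputs, a lock β ∈ {0,1}^λ and a message μ. We need two properties.

- If W is an output of Lock(P,β,μ) and P(y) = β, then Open(W,y) = μ.
- For uniform β, Lock(P,β,μ) is indistinguishable from the output of an efficient simulator given only λ, |μ|, and the size and input length of P.

**Fact 2** [14, 15; perfect correctness in 16]. LWE yields a lockable obfuscator.

If a construction requires longer locks, apply a pseudorandom generator to both β and the output of P.

**Fact 3** [17, 18]. LWE yields bootstrappable encryption. This is semantically secure public-key bit encryption, with decryption algorithm Dc, that has the following feature. For any binary gate g and strings c₁, c₂ of ciphertext length, one can homomorphically evaluate

$$sk\mapsto g\big(\mathrm{Dc}(sk,c_1),\mathrm{Dc}(sk,c_2)\big)$$

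on a bitwise encryption of sk. The result has the length of a fresh ciphertext.

As usual, the LWE errors are truncated so that the worst-case noise bounds give correctness for all coins. Fact 3 does not assume circular security.

## 3. From locators to a counterexample

A *locator* consists of a polynomial ℓ = ℓ(λ) and deterministic polynomial-time algorithms Gen and Find. Both have implicit inputs 1^λ and 1^n, where 1 ≤ n ≤ λ. The first computes a map

$$\mathrm{Gen}:\{0,1\}^n\times\{0,1\}^\ell\to\{0,1\}^\ell .$$

The second takes any z ∈ {0,1}^ℓ and any circuit D : {0,1}^n → {0,1}^ℓ, and returns an n-bit string. We require:

- **(L1) Uniqueness.** If Gen(α,ρ) = Gen(α′,ρ′), then α = α′.
- **(L2) Recovery.** If |D| ≤ 2^n and D(α) = ρ, then Find(Gen(α,ρ),D) = α.
- **(L3) Hiding.** Fix any integer K ≥ 1 and let n = ⌈K log λ⌉. For every polynomial-size B, and uniform α and ρ,
$$\Pr[B(\mathrm{Gen}(\alpha,\rho))=\alpha]\le 2^{-n}+\mathrm{negl}(\lambda).$$

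It is essential that ℓ does not depend on K.

**Proposition 4.** If a locator exists, then some property satisfies conclusions 1–3 of Theorem 1.

**Proof.** Fix λ₀ such that 2ℓ(λ) ≤ 2^{λ²} for all λ ≥ λ₀.

*The property.* Suppose that f has arity m = λ² + n, with λ ≥ λ₀ and 1 ≤ n ≤ λ. Then m determines λ and n. At all other arities, put F(f) = 0.

Write an input of f as (x,u), where x ∈ {0,1}^n and u is a λ²-bit integer. Define the header and the rows of f by

$$z_f=\big(f(0^n,j)\big)_{0\le j<\ell},\qquad R_f(x)=\big(f(x,\ell+j)\big)_{0\le j<\ell}.$$

These occupy disjoint parts of the truth table. Set

$$F(f)=1\iff \exists x\in\{0,1\}^n:\ \mathrm{Gen}(x,R_f(x))=z_f. \tag{1}$$

This definition refers only to f, and it applies to every f.

*The white-box algorithm.* Given a circuit C for f, compute z_f. Using ℓ copies of C, build a circuit D for R_f. There are two cases.

- If |D| > 2^n, test (1) by trying every x.
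- Otherwise compute x = Find(z_f,D), and accept if and only if Gen(x,D(x)) = z_f.

Since λ ≤ m ≤ |C| and |D| ≤ ℓ|C|, both cases take time polynomial in |C|.

The first case is clearly correct. In the second, acceptance exhibits a witness for (1). Conversely, suppose that α witnesses (1). Then z_f = Gen(α,D(α)). By (L2), Find returns α, and the algorithm accepts. This proves conclusion 1.

*The decision tree.* Read z_f. If it is outside the range of Gen, reject. Otherwise it determines a unique address α, by (L1). Read R_f(α) and test the equation in (1). This takes at most 2ℓ queries, proving conclusion 3.

*The black-box lower bound.* For strings z, α and ρ, consider the formula

$$C_{z,\alpha,\rho}(x,u)=\bigvee_{j<\ell}\big([x=0^n]\wedge[u=j]\wedge z_j\big)\ \vee\ \bigvee_{j<\ell}\big([x=\alpha]\wedge[u=\ell+j]\wedge\rho_j\big). \tag{2}$$

The bits of z, α and ρ enter as constants. So the size s of (2) depends only on (λ,n), and s = O(ℓλ²) uniformly in n ≤ λ.

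Suppose that S is a polynomial-time black-box algorithm for F, possibly with advice. There is an integer b, independent of n, such that for large λ it makes at most q = λ^b queries on input (1^m,1^s). Choose n = ⌈(b+1) log λ⌉.

Sample α and ρ uniformly, and put z = Gen(α,ρ). Let f₁ be computed by C_{z,α,ρ}, and let f₀ be computed by C_{z,α,0^ℓ}. Then:

- F(f₁) = 1 always.
- The function f₀ depends only on z.
- The two functions agree at every (x,u) with x ≠ α.

We first bound the probability that F(f₀) = 1. Consider the adversary that, given z, searches for an x with Gen(x,0^ℓ) = z. It has polynomial size, because 2^n ≤ 2λ^{b+1}. If F(f₀) = 1, it finds such an x, and x = α by (L1). Hence (L3) gives

$$\Pr[F(f_0)=1]\le 2^{-n}+\mathrm{negl}(\lambda).$$

Next, let H be the event that S^{f₀} queries a point of the form (α,u). Given z, an adversary can simulate S^{f₀}, choose one of the q query slots uniformly, and output the x-part of that query. It outputs α with probability at least Pr[H]/q. Hence (L3) gives

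$$\Pr[H]\le q\big(2^{-n}+\mathrm{negl}(\lambda)\big)\le 1/\lambda+\mathrm{negl}(\lambda).$$

With the same coins, the runs of S on f₀ and f₁ coincide unless H occurs. Correctness of S now yields

$$\tfrac23\le\Pr[S^{f_1}=1]\le\Pr[S^{f_0}=1]+\Pr[H]\le\tfrac13+\Pr[F(f_0)=1]+\Pr[H]=\tfrac13+o(1).$$

This contradiction proves conclusion 2. ∎

## 4. Constructing a locator

The exhaustive search in Proposition 4 lets us work with less than FHE.

A *succinct homomorphic encryption scheme* has parameters 1 ≤ n ≤ λ and algorithms KeyGen, Enc, Eval and Dec. It encrypts n-bit strings. KeyGen, Enc and Dec run in time poly(λ). Eval and Dec are deterministic, and Eval runs in polynomial time. We require:

- **(H1)** Let (pk,sk) be any output of KeyGen and ct any output of Enc(pk,α). For every single-output circuit D with |D| ≤ 2^n, the string Eval(pk,D,ct) has a fixed length poly(λ) and decrypts under sk to D(α).
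- **(H2)** For each fixed K, with n = ⌈K log λ⌉, and for every α, we have (pk, Enc(pk,α)) ≈ (pk, Enc(pk,0^n)).

Every FHE scheme satisfies these conditions.

**Lemma 5.** Succinct homomorphic encryption and a lockable obfuscator together yield a locator.

**Proof.** To compute Gen(α,ρ), parse a prefix of ρ as (β,ρ₁,ρ₂,ρ₃), with |β| = λ. Compute

$$(pk,sk)=\mathrm{KeyGen}(\rho_1),\qquad ct=\mathrm{Enc}(pk,\alpha;\rho_2),\qquad W=\mathrm{Lock}(P_{sk},\beta,\alpha;\rho_3),$$

where

$$P_{sk}(c_1,\dots,c_\lambda)=\big(\mathrm{Dec}(sk,c_1),\dots,\mathrm{Dec}(sk,c_\lambda)\big).$$

The size of the circuit P_sk depends only on (λ,n). Output z = (pk,ct,W), padded to length ℓ. Here ℓ(λ) is a polynomial that bounds both the output length and the number of bits of ρ used, for all n ≤ λ.

To compute Find(z,D), parse z as (pk,ct,W). Let D_i be the circuit for the i-th output of D. Compute c_i = Eval(pk,D_i,ct) for 1 ≤ i ≤ λ, and return Open(W,(c₁,…,c_λ)). Clock these computations by their time bounds for well-formed inputs. If any step fails, or the result is not an n-bit string, return 0^n.

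*(L1).* Suppose that (pk,ct) arises from both α and α′. Fix one sk such that (pk,sk) is an output of KeyGen. Apply (H1) to the i-th coordinate projection, which has size n ≤ 2^n. The same evaluated ciphertext decrypts under sk to both α_i and α′_i. Hence α = α′.

*(L2).* If D(α) = ρ, then the first λ outputs of D at α form β. By (H1), P_sk(c₁,…,c_λ) = β. So Open returns α.

*(L3).* For uniform ρ, the pair (β,ρ₃) is uniform and independent of (α,pk,sk,ct). We may therefore replace W by a simulated string that depends only on (λ,n). The secret key is then no longer used, so (H2) lets us replace ct by an encryption of 0^n. The resulting header is independent of α. It allows α to be guessed with probability at most 2^{−n}. ∎

Together with Fact 2 and Proposition 4, this proves **Theorem 1 under (A)**.

## 5. Constructions from obfuscation

**Lemma 6** (standard). iO and one-way functions yield a lockable obfuscator.

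**Proof.** Let G be a length-doubling pseudorandom generator, and put τ = G(β). Let Lock(P,β,μ) obfuscate the circuit that maps y to μ if G(P(y)) = τ, and to ⊥ otherwise. Open evaluates the result. Correctness is immediate.

For security, replace τ by a uniform 2λ-bit string. With probability at least 1 − 2^{−λ}, it lies outside the range of G, and the circuit is constantly ⊥. Its obfuscation is then indistinguishable from that of a padded constant circuit. ∎

A *gate scheme* is a semantically secure public-key bit encryption scheme (Kg,E,Dc), together with a randomized algorithm Link and a deterministic algorithm Gate. Ciphertexts have a fixed length ν, and Dc returns a bit on every input. We require:

- **(G1)** For all key pairs (pk,sk) and (pk′,sk′), every output e of Link(pk′,sk), every binary gate g, and all c₁, c₂ ∈ {0,1}^ν,
$$\mathrm{Dc}\big(sk',\mathrm{Gate}(e,g,c_1,c_2)\big)=g\big(\mathrm{Dc}(sk,c_1),\mathrm{Dc}(sk,c_2)\big).$$
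- **(G2)** For every sk and a freshly generated pk′, we have Link(pk′,sk) ≈ Link(pk′,**0**). Here **0** is the zero string of secret-key length.

Fact 3 gives a gate scheme from LWE. Let Link(pk′,sk) consist of pk′ and a bitwise encryption of sk under pk′. Homomorphic evaluation gives (G1), and semantic security gives (G2).

**Lemma 7.** iO and a gate scheme yield succinct homomorphic encryption.

**Proof.** Encryption implies one-way functions, so Fact 1 supplies a puncturable PRF. Put L = 2^n. For a PRF key k and 0 ≤ i ≤ L, write

$$(a_i,b_i)=\mathrm{PRF}_k(i),\qquad (pk_i,sk_i)=\mathrm{Kg}(a_i).$$

For 0 ≤ j ≤ L, define a circuit Π_j on inputs 1 ≤ i ≤ L by

$$\Pi_j(i)=\begin{cases}\mathrm{Link}(pk_i,sk_{i-1};b_i)&\text{if } i\le j,\\ \mathrm{Link}(pk_i,\mathbf 0;b_i)&\text{if } i>j.\end{cases}$$

Indices are written in binary. So these circuits have size poly(λ), uniformly in n ≤ λ.

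The public key is (pk₀, iO(Π_L)), and the secret key is k. Encryption is bitwise under pk₀.

To evaluate D, list its t ≤ L non-input nodes in topological order. After step i, we hold ciphertexts under key i for the inputs and the first i of these nodes. At step i, obtain e = Π_L(i) from the obfuscated circuit. Use Gate with e to compute the next node, and use projection gates to move all earlier values to key i. At the end, output (t,c), where c is the ciphertext of the output node. Decryption derives sk_t from k and returns Dc(sk_t,c).

Evaluation takes time poly(λ,|D|), and (G1) gives (H1).

For (H2), let

$$X_j(\alpha)=\big(pk_0,\ \mathrm{iO}(\Pi_j),\ E(pk_0,\alpha)\big).$$

Fix j ≥ 1. The circuits Π_j and Π_{j−1} agree except at input j. On the other inputs neither uses PRF_k(j), because at input j+1 both use **0** in place of sk_j.

By iO security, we may replace each of them by a circuit that holds the key punctured at j and has its answer at j hardwired. The two resulting experiments differ only in that answer, which is

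$$\mathrm{Link}(pk_j,sk_{j-1};b_j)\quad\text{or}\quad\mathrm{Link}(pk_j,\mathbf 0;b_j).$$

Everything else, including pk₀ and sk_{j−1}, can be produced from the punctured key. By PRF security, replace (a_j,b_j) by uniform strings. The two answers are now indistinguishable by (G2). Thus X_j(α) ≈ X_{j−1}(α).

When n = ⌈K log λ⌉, there are at most 2λ^K such steps. So X_L(α) ≈ X₀(α).

Finally, Π₀ never uses PRF_k(0). Puncture its key at 0, and replace a₀ by a uniform string. Semantic security then gives X₀(α) ≈ X₀(0^n). Hence X_L(α) ≈ X_L(0^n), which is (H2). ∎

Facts 2 and 3, Lemmas 5 and 7, and Proposition 4 prove **Theorem 1 under (B)**.

**Lemma 8.** Assumption (C) yields a gate scheme.

**Proof.** Take a DDH group of prime order p with generator γ. The public key contains the group and

$$(h_1,h_2,h_3)=(\gamma^x,\gamma^y,\gamma^{xy}),$$

for random x and y. The secret key contains the group and x. Encrypt a bit b as

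$$\big(\gamma^r h_2^{\,t},\ h_1^{\,r}h_3^{\,t}\gamma^b\big),$$

for random r and t. A pair (U,V) decrypts to 0 if V = U^x, and to 1 otherwise. Malformed inputs decrypt to 0. Correctness holds for all coins.

Let ν be the ciphertext length. Put w = 2ν + 4 and δ = 2^{−w−λ}.

Call a public key *lossy* if it has h₃ = γ^{xy+1} instead. By DDH, lossy keys are indistinguishable from real ones. Under a lossy key, the exponents of a ciphertext are

$$\big(r+yt,\ xr+(xy+1)t+b\big).$$

This is an affine bijection of (r,t) ∈ Z_p², since its determinant is 1. We sample exponents by reducing sufficiently long random strings modulo p. With polynomially many random bits, encryptions of 0 and 1 under any lossy key are then within statistical distance δ. In particular, the scheme is semantically secure.

Run iO and the puncturable PRF at a security parameter κ = poly(λ) with κ^ε ≥ w + λ. Every polynomial-size adversary then has advantage at most δ against either, for large λ.

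Link(pk′,sk) samples a PRF key k and obfuscates the following circuit, which has w input bits:

$$Q(g,c_1,c_2)=E\Big(pk',\ g\big(\mathrm{Dc}(sk,c_1),\mathrm{Dc}(sk,c_2)\big);\ \mathrm{PRF}_k(g,c_1,c_2)\Big).$$

Gate evaluates the obfuscated circuit. Perfect correctness gives (G1).

For (G2), first make pk′ lossy. This is allowed because Link does not use sk′. For 0 ≤ j ≤ 2^w, let Q_j be the circuit Q with sk replaced by **0** on inputs smaller than j.

To pass from iO(Q_j) to iO(Q_{j+1}), make five changes:

1. Puncture k at j and hardwire the output at j.
2. Replace the encryption coins of that output by uniform coins.
3. Change its plaintext to the one prescribed by Q_{j+1}.
4. Restore the pseudorandom coins.
5. Remove the puncturing and hardwiring.

Changes 1 and 5 preserve the computed function and use iO security. Changes 2 and 4 use PRF security. Change 3 uses lossiness. Each costs at most δ, so the total over all j is at most 5·2^w·δ = 5·2^{−λ}.

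The last circuit is equivalent to Q with **0** in place of sk. Apply iO security once more, and switch pk′ back to a real key. This gives (G2). ∎

Lemmas 5–8 and Proposition 4 prove **Theorem 1 under (C)**. This completes the proof of Theorem 1.

## 6. Formulas and branching programs from LWE alone

**Proof of Theorem 2.** Use the LWE gate scheme, and put d = λ³. Generate independent key pairs (pk_i,sk_i) for 0 ≤ i ≤ d. Publish pk₀ and the links e_i = Link(pk_i,sk_{i−1}) for 1 ≤ i ≤ d. Keep sk_d as the secret key, and encrypt under pk₀.

Evaluate a circuit one layer at a time, using projection gates to carry values forward to level d. This gives (H1) for circuits of depth at most d, of any size.

For (H2), replace e_d, e_{d−1}, …, e₁, in that order, by links with **0** in place of the secret key. When e_i is replaced, sk_i no longer occurs elsewhere in the adversary's view, so (G2) applies. Then use semantic security under pk₀.

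By Fact 2, the proof of Lemma 5 now gives a locator in which (L2) holds for circuits of depth at most d, in place of size at most 2^n. Define F by (1).

Let the input be a formula or branching program of size s. If s > 2^n, test (1) exhaustively. Otherwise convert the input, in polynomial time, to an equivalent circuit of depth O(log² s). For formulas use Spira's balancing procedure. For branching programs use repeated squaring of the transition matrix.

The resulting depth is O(n²), which is at most λ³ once λ₀ is large enough. The circuit D consists of parallel copies of this circuit, so it also has depth at most d. The white-box algorithm of Proposition 4 therefore applies.

The decision tree is unchanged. So is the lower bound: (2) is a formula, and testing its 2ℓ terms in succession gives a branching program whose size is O(ℓλ²) and depends only on (λ,n). ∎

## 7. An easy oracle relative to which the hypothesis holds

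Relative to an oracle Ω, all algorithms may query Ω, and circuits may contain Ω-gates. The size of a circuit now also counts the total fan-in of its oracle gates.

The proof resembles an argument in [7]. A terminating computation sees only finitely much, so one can plant what one needs beyond the part it has seen.

**Proof of Theorem 3.** Call an oracle *admissible* if, for every M, its restriction to {0,1}^M has an ordinary circuit with at most M+1 non-input nodes. This is a separate condition at each length.

Enumerate the clocked probabilistic polynomial-time oracle machines A₁, A₂, …. Say that an oracle Ω *spoils* A if there are oracle circuits C and C′ that compute the same function relative to Ω and satisfy

$$\Pr[A^\Omega(C)=1]>1/3\quad\text{and}\quad\Pr[A^\Omega(C')=1]<2/3.$$

A spoiled machine is not a white-box algorithm for any property. A witness to spoiling depends on only finitely many lengths of Ω.

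Build Ω in stages. At the start of stage e, all lengths below some t_e have been fixed. If some admissible extension spoils A_e, fix enough lengths of that extension to preserve a witness. In either case, fix one further length to be identically zero. The resulting Ω is admissible, so it has linear-size circuits.

Suppose that A = A_e is a white-box algorithm for a property F relative to Ω. By construction, no admissible oracle that agrees with Ω below length t_e spoils A.

Let T(s) be a polynomial bound on the running time of A on circuits of size s. Suppose that f : {0,1}^m → {0,1} is computed relative to Ω by a circuit C of size s. Put

$$M=1+\max\{t_e,\ s,\ T(s)\}.$$

Let Ω′ agree with Ω except at length M, where

$$\Omega'(y_1\cdots y_M)=f(y_1\cdots y_m).$$

Replacing each oracle gate of C by its ordinary circuit shows that f has an ordinary circuit of size at most s. Hence Ω′ is admissible, and it does not spoil A.

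Let C* be the circuit that applies one oracle gate to x0^{M−m}. Relative to Ω′, both C and C* compute f. Also, A cannot query length M on input C. So A^{Ω′}(C) outputs F(f) with probability at least 2/3. Because Ω′ does not spoil A, the same is true of A^{Ω′}(C*).

The black-box algorithm computes M and C* from (m,s) and runs A on C*. It answers queries of length M using f, and all other queries using Ω. This is an exact simulation of A^{Ω′}(C*), and it takes polynomial time. ∎
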